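\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\DeclareMathOperator{\disp}{disp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{The Tits alternative for coarse median spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67}
\keywords{Coarse median space, CAT(0) cubical complex, Tits alternative}

\begin{abstract}
We establish the Tits alternative for coarse median groups of finite rank.
More generally, let $G$ act uniformly properly on a geodesic coarse median
space of finite rank, coarsely preserving the median. Then every subgroup of
$G$ either contains an undistorted free group of rank~$2$ or is finitely
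generated and virtually abelian. The main step is a statement about subsets:
any set of more than polynomially many elements in a ball contains $a,b,c$
such that $ac^{-1}$ and $bc^{-1}$ freely generate a free group.
\end{abstract}

\maketitle

\section{Introduction}

Tits showed that a finitely generated linear group is virtually solvable
unless it has a free subgroup of rank~$2$ \cite{Tits}. When all subgroups of a
group obey this dichotomy, the group is said to satisfy the {\em Tits
alternative}. Sageev and Wise proved the alternative for groups that act
properly on finite dimensional CAT(0) cubical complexes and have finite
subgroups of bounded order \cite{SW}. Their argument descends from a complex
to its hyperplanes.

Cubical geometry has since been extended to Bowditch's {\em coarse median
spaces} \cite{Bow13}, whose definition is recalled in Section~\ref{sec:coarse}.
In a coarse median space of finite rank, every finite configuration resembles
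one in a cubical complex of bounded dimension, up to an additive error that
depends on the number of points. Such a space need not have hyperplanes.
We show that the alternative holds nonetheless.

Call an isometric action on $X$ {\em uniformly proper} if, for each $R$, the
number of $g$ with $d(x,gx)\le R$ is bounded independently of $x\in X$. Call
a finitely generated subgroup {\em undistorted} if its orbit maps are
quasi-isometric embeddings.

\begin{thm}\label{thm:main}
Let $X$ be a geodesic coarse median space of finite rank. Let $G$ act on $X$
uniformly properly, by isometries that coarsely preserve the median. Then
every subgroup of $G$ either contains an undistorted free group of rank~$2$,
or is finitely generated and virtually abelian.
\end{thm}

By a {\em coarse median group} we mean a finitely generated group whose Cayley
graph has a coarse median that the group coarsely preserves. The action on
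the Cayley graph is uniformly proper, so we obtain:

\begin{cor}\label{cor:main}
Every coarse median group of finite rank satisfies the Tits alternative, and
each of its subgroups without a free subgroup of rank~$2$ is finitely
generated and virtually abelian.
\end{cor}

The proof also shows that the finite subgroups of $G$ have bounded order, and
that the stable translation lengths of its infinite order elements are bounded
away from zero. The free subgroups come from the following result, which
assumes no properness and concerns arbitrary finite sets.

\begin{thm}\label{thm:subsets}
Let $G$ act on a geodesic coarse median space $X$ of finite rank, by
isometries that coarsely preserve the median. There are constants $C$ and $D$
with the following property. Let $o\in X$, let $L\ge 1$, and let $F\subset G$
be a finite set with $d(o,ao)\le L$ for all $a\in F$. Then either
\begin{enumerate}
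\item there are $a,b,c\in F$ such that $ac^{-1}$ and $bc^{-1}$ freely generate
an undistorted free group, or
\item some point of $X$ is moved a distance at most $C$ by at least
$|F|/(CL^D)$ elements of $FF^{-1}$.
\end{enumerate}
\end{thm}

In Theorem~\ref{thm:main}, uniform properness cannot be weakened to
properness, even for torsion-free groups. Every finitely generated group acts
metrically properly on the combinatorial horoball over its Cayley graph
\cite{GM}. This horoball is hyperbolic, so it is coarse median of rank~$1$.

Besides \cite{SW}, versions of the alternative are known in the following
nonpositively curved settings:
\begin{enumerate}
\item word-hyperbolic groups \cite{Gro87};
\item mapping class groups \cite{Iva,McC};
\item arbitrary actions on finite dimensional CAT(0) cubical complexes
\cite{CS};
\item actions on median metric spaces of finite rank \cite{Fio};
\item hierarchically hyperbolic groups \cite{DHS};
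\item certain proper actions on products of proper hyperbolic spaces
\cite{CW};
\item actions with bounded stabilizers on $2$-dimensional CAT(0) complexes
\cite{OP}.
\end{enumerate}

The closest results are those of Fioravanti \cite{Fio}, which require an exact
median, and of Durham, Hagen and Sisto \cite{DHS}, which require a hierarchy of
projections to hyperbolic spaces. We need neither.
Corollary~\ref{cor:main} gives a single proof of the alternative in cases
(1), (2) and (5), and in the cocompact case of \cite{SW}; see \cite{Bow13,BHS}
for the coarse medians. The theorem of \cite{SW} also allows actions that are
not uniformly proper, and these are not covered by Theorem~\ref{thm:main}.

Several ingredients come from earlier work. Ping-pong on disjoint halfspaces,
and Ramsey arguments that exploit finite dimension, are familiar from
\cite{CS}. Polynomial growth of intervals is due to Bowditch \cite{Bow14} for
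spaces of bounded geometry; see also \cite{NWZ}. The use of invariant metrics
on asymptotic cones follows Zeidler \cite{Zei}. A translation length gap was
obtained by averaging for hierarchically hyperbolic groups in \cite{AHPZ}.
The new steps are to play ping-pong in an exact median algebra that forgets
only bounded distances, and to turn the failure of ping-pong into a count.

Sageev and Wise asked whether all CAT(0) groups, and all automatic groups,
satisfy the Tits alternative. We do not settle either question. Our theorem
answers them for the groups in these classes that are coarse median of finite
rank, and not all of them are \cite{Hae}. For general CAT(0) groups, torsion
subgroups were recently shown to be finite \cite{HIJKW}. Two further questions
arise from our hypotheses.

\begin{prob}
Does the Tits alternative hold for a finitely generated group $G$ if:
\begin{enumerate}
\item $G$ is a coarse median group of infinite rank?
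\item $G$ is quasi-isometric to a finite dimensional CAT(0) cubical complex?
\end{enumerate}
\end{prob}

\section{Preliminaries}

\subsection{Median algebras and halfspaces}

A {\em median algebra} is a set with a symmetric ternary operation $m$
satisfying $m(a,a,b)=a$ and $m(m(a,b,c),b,d)=m(a,b,m(c,b,d))$. A {\em
halfspace} is a nonempty proper subset $h$ such that $m(a,b,c)\in h$ exactly
when at least two of $a,b,c$ lie in $h$. Its complement $h^*$ is also a
halfspace, and $\{h,h^*\}$ is a {\em wall}. Halfspaces $h,k$ {\em cross} if
the four quadrants $h\cap k$, $h\cap k^*$, $h^*\cap k$, $h^*\cap k^*$ are
nonempty. The {\em rank} is the supremum of the sizes of pairwise crossing
families. The {\em interval} $[a,b]$ is the set of all points $m(a,b,x)$. A
metric $\rho$ is {\em median} if $\rho(a,b)=\rho(a,x)+\rho(x,b)$ exactly when
$x\in[a,b]$. We use the following standard facts \cite{Bow13,Bow16,Rol}.

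\begin{enumerate}
\item Distinct points are separated by a halfspace. Hence $x\in[a,b]$ if and
only if $x$ lies in every halfspace containing $a$ and $b$.
\item The subalgebra generated by $p$ points has at most $2^{2^p}$ elements.
Rank does not increase on passing to subalgebras or quotients.
\item Given a median metric, the walls of any finite subalgebra have positive
weights such that the distance between two of its points is the total weight
of the walls separating them.
\end{enumerate}

Let $P=(p_1,p_2,\dots)$ and $Q=(q_1,q_2,\dots)$ be finite nonempty tuples.
Write $\HH(P|Q)$ for the set of halfspaces containing every point of $Q$ and
no point of $P$. Define points $u(P,Q)$ and $v(P,Q)$ by the following recipe.
Start with $u=p_1$ and $v=q_1$. For each further $q$ in $Q$, replace $v$ by
$m(u,v,q)$. Then, for each further $p$ in $P$, replace $u$ by $m(u,v,p)$.

\begin{lem}\label{lem:bridge}
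Let $u=u(P,Q)$ and $v=v(P,Q)$. Then $\HH(u|v)=\HH(P|Q)$. Moreover, $u$ lies in
every halfspace containing $P$, and $v$ lies in every halfspace containing $Q$.
\end{lem}

\begin{proof}
A halfspace omitting $u$ contains $m(u,v,q)$ exactly when it contains $v$ and
$q$. A halfspace containing $v$ omits $m(u,v,p)$ exactly when it omits $u$ and
$p$. Also $m(u,v,p)\in[u,p]$ and $m(u,v,q)\in[v,q]$. Both assertions follow by
induction.
\end{proof}

A {\em band} is an ordered pair $I=(u,v)$ of distinct points. Its halfspaces
are the members of the nonempty set $\HH(I)=\HH(u|v)$, and its reverse is
$\bar I=(v,u)$. A band $I'$ {\em refines} $I$ if $\HH(I')\subset\HH(I)$. We
write $I<J$ if every halfspace of $J$ is contained in every halfspace of $I$.

Fix $n\ge1$. Let $N$ be a Ramsey number: whenever the edges of the complete
graph on $N$ vertices are colored red, blue and white, there is a red
$(n+1)$-clique, a blue $(n+1)$-clique, or a white triangle.

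\begin{lem}\label{lem:ramsey}
In a median algebra of rank at most $n$, let $I_1,\dots,I_N$ be bands, and let
$\alpha_1,\dots,\alpha_N,\beta_1,\dots,\beta_N$ be automorphisms. After
refining the bands, we can find three indices such that, for any two $j\ne k$
of them,
\begin{enumerate}
\item no halfspace of $\alpha_jI_j$ crosses a halfspace of $\alpha_kI_k$, and
\item no halfspace of $\beta_jI_j$ crosses a halfspace of $\beta_kI_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $h\in\HH(\alpha_jI_j)$ crosses $h'\in\HH(\alpha_kI_k)$, where
$j\neq k$. Choose a point in each quadrant. By Lemma~\ref{lem:bridge}, we can
refine $I_j$ so that every halfspace of $\alpha_jI_j$ divides these four points
as $h$ does. Refine $I_k$ in the same way using $h'$. Now every halfspace of
$\alpha_jI_j$ crosses every halfspace of $\alpha_kI_k$.

The properties ``all pairs cross'' and ``no pair crosses'' both survive further
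refinement. We may therefore arrange that one of them holds for each pair
$\alpha_jI_j,\alpha_kI_k$ and for each pair $\beta_jI_j,\beta_kI_k$. Color
$\{j,k\}$ red if the first pair crosses, blue if only the second does, and
white otherwise. The rank excludes red and blue $(n+1)$-cliques, so there is
a white triangle.
\end{proof}

\subsection{Coarse median spaces}\label{sec:coarse}

A map $\mu\colon X^3\to X$ on a metric space is a {\em coarse median of rank at
most $n$} if there are a constant $K$ and a function $\eta$ with the following
two properties \cite{Bow13}. First,
\begin{equation}\label{eq:lip}
d\big(\mu(a,b,c),\mu(a',b',c')\big)\le K\big(d(a,a')+d(b,b')+d(c,c')\big)+K.
\end{equation}
Second, for each $A\subset X$ with at most $p$ points, there are a finite
median algebra $\Pi$ of rank at most $n$ and maps $\pi\colon A\to\Pi$ and
$\lambda\colon\Pi\to X$ such that, for $a\in A$ and $x,y,z\in\Pi$,
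$$d(a,\lambda\pi a)\le\eta(p),\qquad
d\big(\lambda m(x,y,z),\mu(\lambda x,\lambda y,\lambda z)\big)\le\eta(p).$$
An isometric action of $G$ {\em coarsely preserves} $\mu$ if the distance from
$g\mu(a,b,c)$ to $\mu(ga,gb,gc)$ is bounded independently of $g,a,b,c$.

From now on $X$ is geodesic, $\mu$ has rank at most $n$, and $G$ coarsely
preserves $\mu$. We enlarge $K\ge1$ so that it bounds the last distance, and
so that $\mu(a,a,b)$, $\mu(a,b,a)$ and $\mu(b,a,a)$ always lie within $K$ of
$a$.

Fix a nonprincipal ultrafilter $\omega$ on the positive integers. ``Almost
every $i$'' refers to $\omega$. Let $M$ be the set of {\em all} sequences in
$X$, where $(x_i)$ and $(y_i)$ are identified if
$\lim_\omega d(x_i,y_i)<\infty$. By \eqref{eq:lip}, $\mu$ induces a ternary
operation $m$ on $M$. Every sequence in $G$ induces an automorphism of
$(M,m)$.

\begin{lem}\label{lem:M}
$(M,m)$ is a median algebra of rank at most $n$.
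\end{lem}

\begin{proof}
Take $p$ points of $M$ and apply the definition to their $i$th terms. We may
assume that $\Pi_i$ is generated by the images of these terms. There are then
finitely many possibilities for $\Pi_i$ with its marked generators, so one of
them, $\Pi$, occurs for almost every $i$. The maps $\lambda_i$ give a
homomorphism $\Pi\to M$ whose image contains the $p$ points. The median
identities follow. A family of $n+1$ pairwise crossing halfspaces of $M$ would
be witnessed by finitely many points, and so would pull back to such a family
in some $\Pi$.
\end{proof}

The next two lemmas carry information from $M$ back to $X$. Let $I=(u,v)$ be a
pair of points of $X$ and let $\kappa\ge K$. Say that $y\in X$ is {\em before}
$I$ if $d(\mu(u,v,y),u)\le\kappa$, and {\em after} $I$ if
$d(\mu(u,v,y),v)\le\kappa$. Write $I<_\kappa J$ if every point of $X$ is after
$I$ or before $J$. Note that $I<_\kappa J$ implies $gI<_{\kappa+K}gJ$ for all
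$g\in G$.

\begin{lem}\label{lem:transfer}
Let $I<J$ be bands in $M$, represented by sequences of pairs $I_i$ and $J_i$ in
$X$. There is $\kappa$ such that $I_i<_\kappa J_i$ for almost every $i$.
\end{lem}

\begin{proof}
Write $I=(u,v)$ and $J=(u',v')$. If no $\kappa$ works, we can choose
$y_i\in X$ so that both $d(\mu(u_i,v_i,y_i),v_i)$ and
$d(\mu(u_i',v_i',y_i),u_i')$ have ultralimit $\infty$. Then $y=(y_i)$
satisfies $m(u,v,y)\ne v$ and $m(u',v',y)\neq u'$. The first condition says
that some halfspace of $I$ omits $y$. The second says that some halfspace of
$J$ contains $y$. This contradicts $I<J$.
\end{proof}

\begin{lem}\label{lem:chain}
Let $I_1<_\kappa I_2<_\kappa\dots<_\kappa I_r$ be pairs $I_j=(u_j,v_j)$ in $X$,
and let $\ell>0$. If $d(u_j,v_j)\ge 2\kappa+K+K\ell$ for all $j$, then
$d(u_1,v_r)\ge r\ell$.
\end{lem}

\begin{proof}
By \eqref{eq:lip}, a point before $I_j$ and a point after $I_j$ are at distance
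at least $\ell$. In particular no point is both. It follows that a point before
$I_j$ is before $I_{j+1}$, and that a point after $I_{j+1}$ is after $I_j$.
Thus $u_1$ is before every $I_j$, and $v_r$ is after every $I_j$.

For each $j$, a geodesic from $u_1$ to $v_r$ therefore has an open subarc of
length at least $\ell$ whose points are neither before nor after $I_j$. These
subarcs are disjoint. Indeed, if $j<k$, then a point that is not before $I_k$
is after $I_{k-1}$, and hence after $I_j$.
\end{proof}

\subsection{Asymptotic cones}

Given points $o_i\in X$ and scales $L_i\to\infty$, let $Y$ be the ultralimit of
the pointed spaces $(X,d/L_i,o_i)$. It is a complete geodesic space. It is also
a quotient of the subalgebra of $M$ consisting of the sequences with
$d(o_i,x_i)=O(L_i)$. Hence $Y$ is a median algebra of rank at most $n$, and its
median is Lipschitz. A sequence in $G$ with $d(o_i,g_io_i)=O(L_i)$ induces an
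isometry of $Y$ that preserves $m$.

We rely on the following combination of \cite[Proposition~3.3]{Zei}, which
supplies $\rho$, and \cite[Theorem~1.1]{Bow16}, which constructs $\sigma$
canonically from $\rho$.

\begin{thm}[Zeidler, Bowditch]\label{thm:metrics}
Let $Y$ be a complete geodesic space with a Lipschitz median algebra structure
of finite rank. Then $Y$ has a median metric $\rho$ and a CAT(0) metric
$\sigma$. Both are bi-Lipschitz equivalent to the given metric, and both are
invariant under every isometry that preserves the median.
\end{thm}

\begin{lem}\label{lem:intervals}
There are constants $C_0,D_0$ such that, whenever $L\ge1$ and $d(p,q)\le L$,
the set $\mu(p,q,X)$ is covered by at most $C_0L^{D_0}$ sets of diameter at
most $C_0$.
\end{lem}

\begin{proof}
We claim there is an integer $e$ such that, for $r\ge e$, no set $\mu(p,q,X)$
contains $e$ points whose pairwise distances lie in $[r,4r]$. Otherwise, for
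each $i$ there are $r_i\ge i$ and $i$ such points in some $\mu(p_i,q_i,X)$.
They define points $y_1,y_2,\dots$ of an interval $[p,q]$ of $M$. In the cone
$Y$ with base point $y_1$ and scales $r_i$, their pairwise distances lie in
$[1,4]$.

Fix $t$, and put $u=v(p,(y_1,\dots,y_t))$ and $w=v(q,(y_1,\dots,y_t))$. By
\eqref{eq:lip}, both are represented at distance $O(r_i)$ from $y_1$, so both
define points of $Y$. A halfspace of $M$ that omits $y_k$, where $k\le t$,
omits $p$ or $q$. By Lemma~\ref{lem:bridge} it then omits $u$ or $w$. Thus
$y_1,\dots,y_t\in[u,w]$, in $M$ and hence in $Y$.

Consider the finite subalgebra of $Y$ generated by $u,w,y_1,\dots,y_t$. Each of
its walls separates $u$ from $w$, so any two of its halfspaces containing $w$
are nested or cross. By Dilworth's theorem these halfspaces fall into $n$
chains. Summing the weights along each chain embeds the subalgebra, with the
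metric $\rho$, isometrically in $(\R^n,\ell^1)$. The distances between the
$y_k$ are bounded above and below independently of $t$, which is impossible for
large $t$. This proves the claim.

For $r\geq e$, a subset of $\mu(p,q,X)$ of diameter at most $4r$ is therefore
covered by $e$ subsets of diameter at most $2r$. Since $\mu(p,q,X)$ lies within
$KL+2K$ of $p$, the lemma follows after $\log_2L+O(1)$ repetitions.
\end{proof}

\section{The Main Theorem}

We first prove Theorem~\ref{thm:subsets}, then bound translation lengths from
below, and finally deduce Theorem~\ref{thm:main}. Properness is used only in
the last step.

Let $o\in X$, let $a\in G$, and let $B$ be an $(N-1)$-tuple in $G$. Form the
tuples
$$P=(o,\ Bo),\qquad Q=(ao,\ aB^{-1}o),$$
and run the recipe for $u(P,Q)$ and $v(P,Q)$ with $\mu$ in place of $m$. Denote
the first resulting point by $x_o(a,B)$, and the distance between the two
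points by $\delta_o(a,B)$. In a cubical complex, $\delta_o(a,B)$ would count
the hyperplanes between $o$ and $ao$ that $a$ shares with no member of $B$ when
viewed from either end.

\begin{prop}\label{prop:free}
There is $C_1$ such that for all $o\in X$ and $a_1,\dots,a_N\in G$, one of the
following holds.
\begin{enumerate}
\item For some $j$ we have $\delta_o(a_j,B_j)\le C_1$, where $B_j$ is the tuple
obtained by omitting $a_j$.
\item For some $j,k,l$, the elements $a_ja_l^{-1}$ and $a_ka_l^{-1}$ freely
generate an undistorted free group.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that for each $i$ there is a counterexample
$o_i,a_{1,i},\dots,a_{N,i}$ with $C_1=i$. These define a point $o\in M$ and
automorphisms $a_1,\dots,a_N$ of $M$. Since (1) fails, Lemma~\ref{lem:bridge}
provides bands $I_1,\dots,I_N$ in $M$ such that each $h\in\HH(I_j)$ satisfies
\begin{equation}\label{eq:private}
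o\notin h,\qquad a_ko\notin h,\qquad a_jo\in h,\qquad a_ja_k^{-1}o\in h
\qquad(k\neq j).
\end{equation}
Apply Lemma~\ref{lem:ramsey} with $\alpha_j=1$ and $\beta_j=a_j^{-1}$, and
relabel so that the three indices are $1,2,3$.

Let $j\ne k$ be two of these indices, and let $h\in\HH(I_j)$ and
$h'\in\HH(I_k)$. By \eqref{eq:private}, the point $o$ lies in neither
halfspace, $a_jo$ lies only in $h$, and $a_ko$ lies only in $h'$. Since they do
not cross, $h$ and $h'$ are disjoint. Similarly $o$ lies in neither of
$a_j^{-1}h^*$ and $a_k^{-1}h'^*$, while $a_j^{-1}o$ lies only in the first and
$a_k^{-1}o$ lies only in the second. So these are disjoint too. We have shown
that
\begin{equation}\label{eq:nested}
\bar I_j<I_k\qquad\text{and}\qquad I_j<a_ja_k^{-1}\bar I_k .
\end{equation}

By Lemma~\ref{lem:transfer}, there is $\kappa$ such that, for almost every $i$,
the finitely many relations \eqref{eq:nested} hold for the $i$th terms with
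$<_\kappa$ in place of $<$. The two points of a band are distinct in $M$, so
the distance between their $i$th terms has ultralimit $\infty$. We may thus fix
an $i$ for which the relations hold and all three distances are at least
$2(\kappa+K)+2K$. We drop $i$ from the notation and work in $X$.

Consider the graph with two vertices joined by three edges, labeled
$a_1,a_2,a_3$ and oriented away from the base vertex. Its fundamental group is
free on $a_1a_3^{-1}$ and $a_2a_3^{-1}$. An element of length $w\geq1$ in this
basis is represented by a reduced edge path
$$g=a_{j_1}a_{j_2}^{-1}\cdots a_{j_{2r-1}}a_{j_{2r}}^{-1},$$
where consecutive indices are distinct and $2r\ge w$. Let $g_s\in G$ be the
product of the first $2s$ letters. Consider the sequence
$$I_{j_1},\quad g_1\bar I_{j_2},\quad g_1I_{j_3},\quad g_2\bar I_{j_4},\quad
\dots,\quad g_r\bar I_{j_{2r}}.$$
Each consecutive pair is a translate of a pair in \eqref{eq:nested}, and so is
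related by $<_{\kappa+K}$. Lemma~\ref{lem:chain} with $\ell=1$ gives
$d(o,go)\ge w-c$, where $c$ does not depend on $g$.

The free group therefore maps to $G$ with quasi-isometrically embedded orbits.
The map is injective, since the powers of a nontrivial element of the kernel
would violate this estimate. Thus (2) holds for the $i$th counterexample, a
contradiction.
\end{proof}

When $\delta_o(a,B)$ is small, $a$ is almost determined by a few points in
intervals that depend only on $B$. With $x=x_o(a,B)$, define the {\em
coordinates} of $a$ to be the $2N-2$ points
$$\mu(o,bo,x)\quad\text{and}\quad\mu(o,b^{-1}o,a^{-1}x)\qquad(b\in B).$$

\begin{lem}\label{lem:coordinates}
For each $R$ there is $R'$ such that the following holds for all $o,B,a,a'$.
Suppose that $\delta_o(a,B)\le R$ and $\delta_o(a',B)\le R$, and that
corresponding coordinates of $a$ and $a'$ are within $R$. Then $a'a^{-1}$ moves
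$x_o(a,B)$ a distance at most $R'$.
\end{lem}

\begin{proof}
Otherwise, take counterexamples with $R'=i$ and pass to $M$. Let $x$ and $x'$
be the points associated with $a$ and $a'$. In $M$ we have
$x=u(P,Q)=v(P,Q)$. By Lemma~\ref{lem:bridge}, $x$ lies in every halfspace
containing $o$ and $Bo$, and $a^{-1}x$ lies in every halfspace containing $o$
and $B^{-1}o$. The same holds for $x'$ and $a'^{-1}x'$. The coordinates of $a$
and $a'$ now agree.

If $x\ne x'$, choose a halfspace $h$ that separates them and omits $o$. By
symmetry assume $x\in h$. Then $h^*$ cannot contain all of $Bo$, so $bo\in h$
for some $b\in B$. Now $h$ contains $m(o,bo,x)$ and omits $m(o,bo,x')$, which
is absurd. Hence $x=x'$. The same argument gives $a^{-1}x=a'^{-1}x'$. So
$a'a^{-1}$ fixes $x$ in $M$, contrary to the choice of counterexamples.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subsets}]
Assume that $F$ is nonempty and that conclusion (1) fails. By
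Proposition~\ref{prop:free}, every tuple in $F^N$ has an index $j$ with
$\delta_o(a_j,B_j)\le C_1$. Some $j$ serves for at least $|F|^N/N$ tuples.
Averaging over the other entries, we find a single $B\in F^{N-1}$ such that
$\delta_o(a,B)\le C_1$ for at least $|F|/N$ elements $a\in F$.

The coordinates of these elements lie in the sets $\mu(o,b^{\pm1}o,X)$. By
Lemma~\ref{lem:intervals} and the pigeonhole principle, at least
$$\frac{|F|}{N\,(C_0L^{D_0})^{2N-2}}$$
of them have corresponding coordinates within $C_0$ of one another. Fix one of
these, $a$, and let $a'$ range over all of them. By
Lemma~\ref{lem:coordinates} with $R=\max(C_0,C_1)$, the distinct elements
$a'a^{-1}$ move $x_o(a,B)$ a distance at most $R'$. This is conclusion (2).
\end{proof}

Let $\tau(g)=\lim_k d(x,g^kx)/k$ denote the stable translation length of $g$ on
$X$. The next lemma shows that translation in a cone reflects translation in
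$X$.

\begin{lem}\label{lem:translation}
If a sequence $t=(t_i)$ in $G$ acts on an asymptotic cone $Y$ with positive
stable translation length, then $\lim_\omega\tau(t_i)=\infty$.
\end{lem}

\begin{proof}
Let $\lambda>0$ be the stable translation length of $t$ in the median metric
$\rho$, and fix $y\in Y$. Choose $l\ge1$ with
$\rho(y,t^ly)\le(1+\frac1{2N})l\lambda$. Put $s=t^l$ and $y_j=s^jy$. By
subadditivity, $\rho(y_j,y_k)\ge|j-k|\,l\lambda$.

Work in the finite subalgebra generated by $y_{-N},\dots,y_N$. The sum of the
$2N$ consecutive distances exceeds $\rho(y_{-N},y_N)$ by at most $l\lambda$. A
wall that is crossed more than once by this sequence contributes at least twice
its weight to the excess. Such walls thus have total weight at most
$l\lambda/2$, which is less than $\rho(y_0,y_1)$. Hence some wall separates
$P=(y_{-N},\dots,y_0)$ from $Q=(y_1,\dots,y_N)$, and so $u(P,Q)\ne v(P,Q)$ in
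$Y$.

Lift $y$ to $M$, keeping the notation $y_j=s^jy$. The points $u(P,Q)$ and
$v(P,Q)$ are distinct in $M$ as well, and form a band $I$ with
$\HH(I)=\HH(P|Q)$. Let $h,h'\in\HH(I)$ and $1\le e<N$. Then $y_0$ lies in
neither $h$ nor $s^eh'$, the point $y_1$ lies only in $h$, and $y_{e+1}$ lies in
both. So if $h$ and $s^eh'$ do not cross, then $s^eh'\subset h$.

Apply Lemma~\ref{lem:ramsey} to $N$ copies of $I$, with $\alpha_j=s^j$ and
$\beta_j=s^{-j}$. Take two of the resulting indices $j<k$, and put $e=k-j$. By
the previous paragraph, the refinements $I_j$ and $I_k$ satisfy
$$I_j<s^eI_k\qquad\text{and}\qquad I_k<s^eI_j.$$
Fix any $\ell>0$. By Lemma~\ref{lem:transfer}, for almost every $i$ we can apply
Lemma~\ref{lem:chain}, with this $\ell$, to the $i$th terms of the chains
$$I_j,\quad s^eI_k,\quad s^{2e}I_j,\quad\dots,\quad s^{2er}I_j$$
for all $r$ at once. This gives $\tau(t_i^{2el})\ge2\ell$. Since $e$ and $l$ do
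not depend on $\ell$, the lemma follows.
\end{proof}

For a finite set $S\subset G$, put
$\disp(S)=\inf_{x\in X}\max_{s\in S}d(x,sx)$.

\begin{prop}\label{prop:disp}
There is $C_2$ such that $\disp(S)\le C_2$ in each of the following cases:
\begin{enumerate}
\item $S$ is a finite subgroup of $G$;
\item $S=\{g^j:|j|\le k\}$, where $k\ge1$ and $\tau(g^k)\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
Otherwise there are sets $S_i$, all of the same type, with
$L_i=\disp(S_i)\to\infty$. Choose points $o_i$ that $S_i$ moves by at most
$L_i+1$. Let $Y$ be the corresponding cone, with its CAT(0) metric $\sigma$.
Let $\mathcal S$ be the set of isometries of $Y$ induced by sequences
$s_i\in S_i$. There are constants $c,R>0$ such that $\mathcal S$ moves the base
point by at most $R$, while each point of $Y$ is moved by at least $c$ by some
member of $\mathcal S$.

In case (1), $\mathcal S$ is a group with a bounded orbit. It fixes the
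circumcenter of that orbit, a contradiction.

In case (2), write $S_i=\{g_i^j:|j|\le k_i\}$ and $t=(g_i^{k_i})$. By
Lemma~\ref{lem:translation}, $t$ has zero stable translation length on $Y$. The
members of $\mathcal S$ commute, so the nonempty convex set
$$Z=\{y\in Y:\sigma(y,sy)\le R\text{ for all }s\in\mathcal S\}$$
is invariant under $t$. The midpoint of $y$ and $ty$ is moved by $t$ at most
$\frac12\sigma(y,t^2y)$. Applying this also to $t^2,t^4,\dots$ shows that the
infimal displacement of $t$ on $Z$ is zero. Given $\epsilon>0$, choose $y\in Z$
with $\sigma(y,ty)\le\epsilon$.

Let $\Omega$ be the set of points $(g_i^{j_i})y$ with $0\le j_i<k_i$. It has a
circumcenter $z$ and circumradius $r\le R$. Let $s\in\mathcal S$. Each point of
$s^{-1}\Omega$ has the form $t^ep$ with $p\in\Omega$ and $|e|\le1$, and so lies
within $\epsilon$ of $\Omega$. Therefore $\Omega$ lies in the ball of radius
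$r+\epsilon$ about $sz$. The CAT(0) inequality gives
$$\sigma(z,sz)^2\le(r+\epsilon)^2-r^2\le2R\epsilon+\epsilon^2 .$$
For small $\epsilon$ this is less than $c^2$ for every $s\in\mathcal S$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By uniform properness, there is an integer $\nu$ bounding the number of
elements of $G$ that move any given point by at most $\max(C,C_2+1)$.
Proposition~\ref{prop:disp} shows that finite subgroups of $G$ have order at
most $\nu$. It also shows that
\begin{equation}\label{eq:gap}
\tau(g)>1/\nu\qquad\text{whenever $g$ has infinite order.}
\end{equation}
Indeed, otherwise $\tau(g^\nu)\le1$, and the $2\nu+1$ elements $g^j$ with
$|j|\le\nu$ would all move some point by at most $C_2+1$.

Let $H\le G$ contain no undistorted free group of rank~$2$. By
Theorem~\ref{thm:subsets},
$$\big|\{h\in H:d(o,ho)\le L\}\big|\le\nu CL^D\qquad(L\ge1).$$
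Each finitely generated subgroup of $H$ thus has polynomial growth of degree at
most $D$, and is virtually nilpotent by Gromov's theorem \cite{Gro81}. A
nonabelian torsion-free nilpotent group contains a nontrivial central
commutator $z=[x,y]$. Then $z^{k^2}=[x^k,y^k]$, so $\tau(z)=0$, which
\eqref{eq:gap} forbids. Hence each finitely generated subgroup of $H$ is
virtually free abelian of rank at most $D$.

It remains to prove that $H$ is finitely generated. We adapt the ascending
chain argument of \cite[II.7]{BH}. Choose $A\le H$ isomorphic to $\Z^r$ with
$r$ maximal. Every finitely generated $H'$ with $A\le H'\le H$ contains $A$
with finite index. It suffices to bound this index independently of $H'$,
since an $H'$ attaining the largest index must equal $H$.

We first find a subgroup $A'\cong\Z^r$ of $H'$ whose index is at most some
$b=b(r,\nu)$. Let $E$ be the centralizer in $H'$ of a finite index normal
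subgroup isomorphic to $\Z^r$. Then $H'/E$ is a finite subgroup of
$GL_r(\Z)$, so its order is bounded in terms of $r$. The center of $E$ has
finite index, so $[E,E]$ is finite by Schur's theorem. The torsion elements of
$E$ therefore form a finite normal subgroup $T$, with $|T|\le\nu$ and
$E/T\cong\Z^r$. For $x,y\in E$, the element $z=x^{\nu!}$ centralizes $T$, whence
$[z^{\nu!},y]=[z,y]^{\nu!}=1$. So the $(\nu!)^2$-th powers of lifts of a basis
of $E/T$ generate the required $A'$.

The subgroup $A_0\le A$ of $b!$-th powers lies in $A'$ and does not depend on
$H'$. Fix a basis $f_1,\dots,f_r$ of $A_0$ and an integer
$q>\nu\sum_j\tau(f_j)$. On the abelian group $A'$ the function $\tau$ is
subadditive and homogeneous, so it extends to a seminorm on $A'\otimes\R$.
Divide the parallelepiped $\sum_j[0,1)f_j$ into $q^r$ congruent boxes. Two
distinct elements of $A'$ in the same box would differ by an element violating
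\eqref{eq:gap}. Hence $[A':A_0]\le q^r$, and $[H':A]\le bq^r$.
\end{proof}

\end{document}
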